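\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\RM}{\operatorname{RM}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\Sur}{\operatorname{Sur}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{The distribution of ranks of randomly punctured Reed--Muller codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting distribution of the dimension of the space of polynomials of degree at most $r$ that vanish on a random subset of $\F_2^m$, when the number of points is within a constant of the number of monomials. For every $\gamma<1/2$ and all $1\le r\le\gamma m$, it is the distribution given by a uniformly random matrix. It follows that Reed--Muller codes achieve capacity for random erasures, with bounded overhead, whenever the ratio of the degree to $m$ stays away from $1/2$. This answers the erasure question of Abbe, Shpilka, and Wigderson in that range. The proof uses a truncated first moment in a setting in which the moments diverge.
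\end{abstract}

\maketitle

\section{Introduction}

Given $S\subset\F_2^m$, let $I(S)$ be the space of multilinear polynomials over $\F_2$ of degree at most $r$ that vanish on $S$. There are $K=\sum_{i\le r}\binom mi$ monomials, so $\dim I(S)\ge K-|S|$. How many random points does it take to force $I(S)=0$, and how many random points impose independent conditions? Abbe, Shpilka, and Wigderson \cite{ASW} asked whether Reed--Muller codes achieve capacity for random erasures in all ranges of parameters. For $r/m$ bounded below $1/2$, this means that both answers should be $(1+o(1))K$. In that range it has been proved when $r/m$ is below a small constant \cite{ASW,SS,BHSS}. We show that both answers are $K+O(1)$ in the whole range, and we find the limiting distribution.

\begin{theorem}\label{T:Main}
Fix $\gamma<1/2$ and integers $v$ and $k\ge\max(0,-v)$. Let $r=r(m)$ satisfy $1\le r\le\gamma m$, and let $S$ be a uniformly random subset of $\F_2^m$ of size $K+v$. Then
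$$
\lim_{m\to\infty}\P(\dim I(S)=k)=2^{-k(k+v)}\,\frac{\prod_{i>k}(1-2^{-i})}{\prod_{i=1}^{k+v}(1-2^{-i})}.
$$
\end{theorem}

The limit does not depend on $r$. For example, exactly $K$ random points determine a polynomial of degree at most $r$ with probability tending to $\prod_{i\ge1}(1-2^{-i})\approx .2888$. With ten more points the limit exceeds $.999$.

Write $\RM(m,r)$ for the Reed--Muller code of polynomials of degree at most $r$. Its dual is $\RM(m,m-r-1)$, and Theorem~\ref{T:Main} describes both codes on the erasure channel.

\begin{corollary}\label{C:BEC}
Let $r$ be as in Theorem~\ref{T:Main} and fix $z\in\R$. Mark each point of $\F_2^m$ independently with probability $(K+z\sqrt K)/2^m$. Let $\Phi$ be the standard normal distribution function.
\begin{enumerate}
\item The probability that words of $\RM(m,r)$ are determined by their marked coordinates tends to $\Phi(z)$.
\item The probability that words of $\RM(m,m-r-1)$ are determined by their unmarked coordinates tends to $1-\Phi(z)$.
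\end{enumerate}
No linear codes of the same lengths and dimensions give larger limits. In particular, both families achieve capacity for random erasures.
\end{corollary}

We deduce Theorem~\ref{T:Main} from two moment bounds. The \emph{bias} of a polynomial $f$ is the average of $(-1)^{f(x)}$ over $\F_2^m$. An \emph{$r$-cycle} is a subset of $\F_2^m$ on which every polynomial of degree at most $r$ sums to $0$.

\begin{theorem}\label{T:Mom}
Fix $\gamma<1/2$, $\eps>0$, and an integer $u\ge0$. Let $1\le r\le\gamma m$, and let $S$ be a uniformly random set of $K-u$ points. There is an event $\mathcal E$ with $\P(\mathcal E)\to1$ such that
$$
\E\big(1_{\mathcal E}\cdot\#\{f\in I(S): f\ne0,\ |\bias f|>\eps\}\big)\to0 .
$$
\end{theorem}

\begin{theorem}\label{T:Dual}
Fix $0<\gamma_0<\gamma<1/2$. There is a $\delta>0$ such that for $\gamma_0m\le r\le\gamma m$, the expected number of non-empty $r$-cycles of size at most $\delta K$ in a uniformly random set of $K$ points tends to $0$.
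\end{theorem}

\subsection{Reed--Muller codes and erasures}
For an introduction to these codes and their open problems, see the survey \cite{ASY}. Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu, and Urbanke \cite{KKM} proved that Reed--Muller codes of constant rate achieve capacity for erasures. Reeves and Pfister \cite{RP} and Abbe and Sandon \cite{AS} extended this to symmetric channels. Constant rate forces $r=m/2+O(\sqrt m)$.

When $r/m$ stays below $1/2$, the rates of $\RM(m,r)$ and its dual tend to $0$ and $1$ exponentially fast. Here capacity for $\RM(m,r)$ was proved for $r=o(m)$ in \cite{ASW}, and for $r\le m/50$ by Sberlo and Shpilka \cite{SS}. Capacity for the dual code was proved for $r=o(\sqrt{m/\log m})$ in \cite{ASW}, and for $r/m$ below a small absolute constant by Bhandari, Harsha, Saptharishi, and Srinivasan \cite{BHSS}. These are the closest earlier results that we know of. Each locates the threshold to within $o(K)$ points. Theorem~\ref{T:Main} raises the constants to $1/2$ and replaces $o(K)$ by $O(1)$.

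For quadratic forms, a threshold of bounded width appears in work of Cascudo, Cramer, Mirandola, and Z\'emor \cite{CCMZ}. At constant rate, Hassani, Kudekar, Ordentlich, Polyanskiy, and Urbanke \cite{HKOPU} showed that the transition is nearly as narrow as for a random code, without locating it to the same precision.

\subsection{Why those probabilities: the relation to random matrices}
Let $M$ be the $K\times|S|$ matrix of values of the monomials on $S$. Then $I(S)$ is dual to the cokernel of $M$. The limit in Theorem~\ref{T:Main} is the one for a uniformly random matrix of this shape over $\F_2$ (see \cite{FG}). For $v=0$, it is the distribution of the $2$-rank of a Cohen--Lenstra random group \cite{CL}.

Wood \cite{W17} introduced a method for proving that such distributions are universal. She applied it to sandpile groups of random graphs, and then to matrices with independent entries \cite{W19}. It has since been carried to sparse and partially random matrices \cite{JLY,Raj}, and the Cohen--Lenstra law is now also known at odd primes for determinantal hypertrees \cite{Jung}. Our matrix has very little randomness. A column has $K$ entries but is determined by $m$ bits, and $m=O(\log K)$ when $r$ is proportional to $m$.

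\subsection{Our method to bound the moments}
As in \cite{W17}, we study a random cokernel through the expected number of its surjections onto a fixed group. For the group $\Z/2\Z$, this moment is
$$
\E\big(\#\Sur(\operatorname{cok}M,\Z/2\Z)\big)=\sum_{f\ne0}\P(f\text{ vanishes on }S).
$$
Wood sorts the candidate surjections by a parameter she calls depth. A deep surjection is more likely to descend to the cokernel, but there are few of them, and the second effect wins. Our first-moment bound makes a similar comparison, with two differences.

First, the moments here can be infinite in the limit. Suppose $r\sim\gamma m$ and $|S|=K$. The event that $S$ lies in a given hyperplane has probability $2^{-(1+o(1))K}$ and forces $\dim I(S)\ge(\gamma+o(1))K$. So $\E(|I(S)|^k)$ diverges once $k\gamma>1$. The multiples of a linear form make even the first moment diverge once $\gamma>\log_2(4/3)$. This is why Theorem~\ref{T:Mom} needs the event $\mathcal E$.

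Second, we sort by a different parameter, for which we borrow the name depth. To each $f$ we attach a set $B(f)$, taken from a small list, outside of which $f$ is nearly unbiased. The depth $\alpha$ of $f$ is the density of $B(f)$. On the event that $S$ meets every set on the list in about the right proportion, $f$ vanishes on $S$ with probability at most about $2^{-(1-\alpha)K}$. The main point is that even a slight bias on $B(f)$ nearly determines $f$ there. Hence there are at most about $2^{K-\rk B}$ polynomials with $B(f)=B$, where $\rk B$ is the number of independent conditions that $B$ imposes. For $\gamma<1/2$ and $0<\alpha<1$, this rank exceeds $\alpha K$ by a constant multiple of $K$, which is the saving we need.

The sets $B(f)$ come from the inverse theorem for the Gowers norms \cite{TZ}. Higher-order Fourier analysis was applied to list decoding of Reed--Muller codes of bounded degree by Bhowmick and Lovett \cite{BL}. For polynomials of very low weight, and for small $r/m$, we use the approximation by derivatives of Kaufman, Lovett, and Porat \cite{KLP}, as refined in \cite{ASW,SS}. Sections~\ref{S:Low} and~\ref{S:Small} are variants of those arguments.

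Cycles are the Fourier dual side of the moment, since $|I(S)|$ is $2^{K-|S|}$ times the number of cycles in $S$. We count short cycles by encoding them one coordinate at a time. Either a coordinate is cheap to record, or many points are forced by the others. In the second case we discard those points, using a classical observation on Cayley--Bacharach sets (see \cite{EGH}) to continue.

\subsection{Our method to obtain the distribution}
Because the higher moments diverge, we do not use Wood's solution of the moment problem. By Theorem~\ref{T:Mom}, a new point rarely creates a cycle. By Theorem~\ref{T:Dual}, any cycle contains a positive fraction of the points. Since the points are exchangeable, there is usually no cycle at all. The principle that large distance gives a sharp threshold is familiar from \cite{TiZ}. The last few points then behave like uniformly random vectors.

\subsection{Further questions}
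Our proof does not cover the range $r/m\to1/2$, and it gives no useful rate of convergence. It would be very interesting to know whether Theorem~\ref{T:Main} holds at constant rate. One can also regard $M$ as an integer matrix and ask whether its cokernel follows the Cohen--Lenstra distribution at every prime.

\subsection{Outline of the paper}
Sections~\ref{S:Back} and~\ref{S:Rank} collect preliminaries. We prove Theorem~\ref{T:Mom} in Sections~\ref{S:Low} through~\ref{S:Together}, and Theorem~\ref{T:Dual} in Section~\ref{S:Dual}. We deduce Theorem~\ref{T:Main} in Section~\ref{S:Dist} and give the consequences for decoding in Section~\ref{S:Codes}.

\section{Background}\label{S:Back}

\subsection{Notation}
We fix $\gamma$ with $1/4\le\gamma<1/2$, which loses no generality, and put $\kappa=1/2-\gamma$ and $N=2^m$. Limits are as $m\to\infty$, uniformly for $r$ in the stated range. The \emph{density} of $X\subset\F_2^m$ is $|X|/N$. We write $\Ent$ for the binary entropy function. We use the standard bounds $\sum_{i\le x}\binom ni\le(en/x)^x$ for real $0<x\le n$, and $\sum_{i\le x}\binom ni\le2^{\Ent(x/n)n}$ for $x\le n/2$.

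\subsection{Polynomials}
Let $K(m,r)=\sum_{i\le r}\binom mi$, so that $K=K(m,r)\le2^{\Ent(\gamma)m}=o(N)$. Comparing binomial coefficients term by term, and using $K(i,r)=K(i-1,r)+K(i-1,r-1)$, we have
\begin{equation}\label{E:ratio}
K(i-1,r-1)\le\tfrac riK(i,r),\qquad K(i-1,r)\ge\max\left(\tfrac12,1-\tfrac ri\right)K(i,r),
\end{equation}
and
\begin{equation}\label{E:degree}
K(m,r)\le(1+m/r)K(m,r-1).
\end{equation}
Also $K(m,r)\ge(m/r)^r$. Since $r\log(m/2r)$ is concave in $r$, for large $m$ we have
\begin{equation}\label{E:big}
(m/2r)^r\ge m^5\qquad\text{for }6\le r\le\gamma m.
\end{equation}

The \emph{weight} $\wt f$ is the density of the support of $f$, so $\bias f=1-2\wt f$. A non-zero $f\in\RM(m,r)$ has weight at least $2^{-r}$. The non-empty $r$-cycles are the supports of the non-zero words of $\RM(m,m-r-1)$, so they have at least $2^{r+1}$ points.

\subsection{Ranks and cycles}
For $X\subset\F_2^m$, let $\rk_r(X)=K-\dim I(X)$. This is the rank of the functionals $f\mapsto f(x)$ on $\RM(m,r)$, for $x\in X$. An \emph{$r$-basis} of $X$ is a maximal subset on which these functionals are independent. Under symmetric difference, the $r$-cycles in $X$ form a vector space of dimension
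$$\nu_r(X)=|X|-\rk_r(X).$$
The \emph{$r$-closure} of $X$ is the common zero set of $I(X)$. It has the same rank as $X$. A point $x\notin X$ lies in it if and only if $x$ lies in an $r$-cycle contained in $X\cup\{x\}$.

\begin{theorem}[Wei \cite{Wei}; see also \cite{KS,BHL}]\label{T:Wei}
If $X\subset\F_2^m$ and $|X|\ge2^j$, then $\rk_r(X)\ge K(j,r)$.
\end{theorem}

\subsection{Random sets}
Let $x_1,x_2,\dots$ be a uniformly random ordering of $\F_2^m$, and let $S_s=\{x_1,\dots,x_s\}$. Then
\begin{equation}\label{E:vanish}
\P(f\in I(S_s))\le(1-\wt f)^s=2^{-s}(1+\bias f)^s.
\end{equation}
We use Hoeffding's inequality, which also holds for sampling without replacement \cite{Hoe}.

\subsection{Gowers norms}
For $h=(h_1,\dots,h_d)\in(\F_2^m)^d$ and $\omega\in\F_2^d$, write $\omega h=\sum_i\omega_ih_i$. For $g:\F_2^m\to\R$, the Gowers norm is defined by $\|g\|_{U^d}^{2^d}=\E_{x,h}\prod_\omega g(x+\omega h)$. We have $\|g\|_{U^d}\le\|g\|_\infty$, and the Gowers--Cauchy--Schwarz inequality \cite{Gow} states that
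\begin{equation}\label{E:GCS}
\Big|\E_{x,h}\prod_\omega g_\omega(x+\omega h)\Big|\le\prod_\omega\|g_\omega\|_{U^d}.
\end{equation}
Let $\mathcal Q_d$ be the set of $Q:\F_2^m\to\R/\Z$ with $Q(0)=0$ all of whose $d$-fold additive differences vanish. These are the non-classical polynomials of degree less than $d$.

\begin{theorem}[Tao and Ziegler \cite{TZ}]\label{T:Inv}
For $d\ge1$ and $\theta>0$ there is a $c>0$, independent of $m$, such that the following holds. If $\|g\|_\infty\le1$ and $\|g\|_{U^d}\ge\theta$, then $|\E_x\,g(x)e^{-2\pi iQ(x)}|\ge c$ for some $Q\in\mathcal Q_d$.
\end{theorem}

By the classification in \cite{TZ}, each $Q\in\mathcal Q_d$ takes values in $2^{-d}\Z/\Z$. It is determined by its values at the points with fewer than $d$ non-zero coordinates, so $|\mathcal Q_d|\le2^{d(m+1)^d}$.

\section{Basic estimates on ranks}\label{S:Rank}

The two lemmas in this section are of a standard kind. Let
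$$\varrho(\alpha)=\alpha+\kappa\alpha(1-\alpha).$$

\begin{lemma}[Rank of a dense set]\label{L:Rank}
If $B\subset\F_2^m$ has density $\alpha$, then $\rk_r(B)\ge\alpha K$. If $r\le\gamma m$, then $\rk_r(B)\ge(\varrho(\alpha)-e^{-\kappa^2m/2})K$.
\end{lemma}

\begin{proof}
We may assume $0<\alpha<1$. Identify monomials with subsets of $\{1,\dots,m\}$, and order them by degree and then lexicographically. Let $\mathcal D$ be the set of monomials that, as functions on $B$, are not linear combinations of earlier ones. Then $|\mathcal D|=|B|$, and $\rk_r(B)$ is the number of members of $\mathcal D$ of degree at most $r$. Multiplying a relation by a new variable shows that $\mathcal D$ is closed under taking subsets. Hence the proportion $D_i$ of monomials of degree $i$ that lie in $\mathcal D$ is non-increasing in $i$. It follows that $\rk_r(B)/K\ge\max(\alpha,D_r)$.

Let $\mu(p)$ be the probability that a $p$-random subset lies in $\mathcal D$, so $\mu(1/2)=\alpha$. The Margulis--Russo formula and the Poincar\'e inequality (see \cite{OD}) give
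$$-\mu'(p)\ge\frac{\mu(p)(1-\mu(p))}{p(1-p)}.$$
Take $p=1/2-\kappa/2$ and integrate from $p$ to $1/2$. We get $\frac{\mu(p)}{1-\mu(p)}\ge\frac{1-p}p\cdot\frac\alpha{1-\alpha}$, and therefore
$$\mu(p)\ge\alpha+\tfrac{1-2p}{1-p}\,\alpha(1-\alpha)\ge\varrho(\alpha).$$
Finally, $\mu(p)\le D_r+\P(\mathrm{Bin}(m,p)<r)\le D_r+e^{-\kappa^2m/2}$.
\end{proof}

\begin{lemma}[Polynomials close to a given function]\label{L:List}
Let $0<\tau\le1/2$, let $B\subset\F_2^m$, and let $w:B\to\F_2$. Suppose every member of a non-empty family $\mathcal F\subset\RM(m,r)$ differs from $w$ at no more than $\tau^2N$ points of $B$. Then there is a $B'\subset B$ with $|B\setminus B'|\le\tau N$ and
$$\log_2|\mathcal F|\le K-\rk_r(B')+\Ent(\tau)K.$$
\end{lemma}

\begin{proof}
Take $f$ uniformly at random from $\mathcal F$, and let $B'=\{x\in B:\P(f(x)\ne w(x))\le\tau\}$. Markov's inequality gives $|B\setminus B'|\le\tau N$. Let $T$ be an $r$-basis of $B'$. The restriction $f|_T$ has entropy at most $\Ent(\tau)|T|\le\Ent(\tau)K$. Given $f|_T$, there are at most $2^{K-|T|}$ possibilities for $f$.
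\end{proof}

\section{Bounding the moment I: Polynomials of low weight}\label{S:Low}

The polynomials of very low weight are the likeliest to vanish on $S$. We first show that there are too few of them to matter.

\begin{lemma}\label{L:Low}
There is a $\beta=\beta(\gamma)\in(0,1/4)$ such that for $1\le r\le\gamma m$,
$$\sum_{f\in\RM(m,r),\ 0<\wt f\le\beta}(1-\wt f)^{K/2}\to0.$$
\end{lemma}

\begin{proof}
Let $W_j$ be the number of $f$ of weight at most $2^{-j}$, so $W_{r+1}=1$. Let $3\le j\le r$ and $d=j-2$, and suppose $\wt f\le2^{-j}$. For $h\in(\F_2^m)^d$ put $D_hf(x)=\sum_\omega f(x+\omega h)$. For fixed $x$ and random $h$, the points $x+\omega h$ with $\omega\ne0$ are each uniform, so $\P(D_hf(x)\ne f(x))\le2^d2^{-j}=1/4$. The majority of $8(j+2)$ independent such values is wrong with probability at most $e^{-(j+2)}$. So some choice of $8(j+2)$ tuples $h$ gives a majority function that differs from $f$ on a set of density at most $2^{-j-2}$.

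The function $D_hf$ is $0$ if the $h_i$ are dependent. Otherwise it is a polynomial of degree at most $r-d$ on the quotient by their span. By \eqref{E:ratio}, $K(m-d,r-d)\le\gamma^dK$, so there are at most $2^{dm+\gamma^dK}$ possible pairs $(h,D_hf)$. Two polynomials that give the same majority function differ by a polynomial of weight at most $2^{-j-1}$. Thus
$$\log_2W_j\le\log_2W_{j+1}+8(j+2)(jm+\gamma^{j-2}K).$$
Summing, we obtain $\log_2W_\ell\le C(m^4+\ell\gamma^{\ell-2}K)$ for $3\le\ell\le r$, where $C$ is absolute.

As $\gamma<1/2$, we can choose $\ell_0\ge6$ so that $C\ell\gamma^{\ell-2}\le2^{-\ell-4}$ for all $\ell\ge\ell_0$. Put $\beta=2^{-\ell_0}$. If $r<\ell_0$, the sum in the lemma is empty. Otherwise $2^{-r}K\ge m^5$ by \eqref{E:big}, so for large $m$ we have $\log_2W_\ell\le2^{-\ell-3}K$ whenever $\ell_0\le\ell\le r$. The weights in $(2^{-\ell-1},2^{-\ell}]$ then contribute at most $W_\ell\exp(-2^{-\ell-2}K)\le\exp(-m^5/8)$. There are at most $m$ values of $\ell$.
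\end{proof}

\section{Bounding the moment II: Small degrees}\label{S:Small}

When $r/m$ is small, the first moment needs no truncation, and it is enough to sort the polynomials by their bias.

\begin{lemma}[Counting polynomials of given bias]\label{L:Bias}
For each $\xi>0$ there is an integer $c\ge1$ such that if $\ell\ge1$ and $d=2\ell+c\le m/2$, then
$$\#\{f\in\RM(m,r):\bias f\ge2^{-\ell}\}\le2^{K-(1-\xi)K(m-d,r)+md}.$$
\end{lemma}

\begin{proof}
Choose $c$ so that $\tau=2^{(1-c)/2}$ satisfies $\tau\le1/2$ and $\tau+\Ent(\tau)\le\xi$. Let $\bias f\ge2^{-\ell}$. For random $x$ and $h\in(\F_2^m)^d$, the points $x+\omega h$ are uniform and pairwise independent. By Chebyshev's inequality, the average of $(-1)^f$ over them is non-positive with probability at most $4^\ell2^{-d}=2^{-c}$. The $h_i$ are linearly independent with probability at least $1/2$. So there is a $d$-dimensional subspace $U$ such that $(-1)^f$ has positive average on all but a fraction $\tau^2$ of the cosets of $U$.

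The $U$-invariant members of $\RM(m,r)$ form a copy of $\RM(m-d,r)$, of dimension $K'=K(m-d,r)$. There are at most $2^{md}$ choices of $U$, and $2^{K-K'}$ classes modulo this subspace. Fix $U$ and a representative $f_0$ of a class, and write $f=f_0+g$. On each coset, at most one value of $g$ makes the average positive. So $g$ agrees with a function determined by $f_0$ on all but a fraction $\tau^2$ of the cosets. By Lemmas~\ref{L:List} and~\ref{L:Rank}, there are at most $2^{(\tau+\Ent(\tau))K'}$ such $g$.
\end{proof}

\begin{proposition}\label{P:Small}
There is an absolute constant $\gamma_0\in(0,1/4)$ such that for fixed $u\ge0$ and $1\le r\le\gamma_0m$,
$$\sum_{f\ne0,\ \bias f>K^{-2}}\P(f\in I(S_{K-u}))\to0.$$
\end{proposition}

\begin{proof}
For $r=1$ the sum is empty, so let $r\ge2$. Let $\beta=\beta(1/4)$. By Lemma~\ref{L:Low} and \eqref{E:vanish}, we need only consider $f$ with $\bias f<1-2\beta$. Put
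$$\lambda_\ell=\log_2\big(1+\min(2^{1-\ell},1-2\beta)\big).$$
Since $\lambda_\ell\le\lambda_1<1$ and $\lambda_\ell\le3\cdot2^{-\ell}$, there is an absolute $\xi\in(0,1/2)$ with $\lambda_\ell\le(1-\xi)^{\ell+3}$ for all $\ell\ge1$. Take $c$ from Lemma~\ref{L:Bias}. Choose $\gamma_0$ so that $(1-2\gamma_0)^{c+2}\ge1-\xi$ and $\Ent(\gamma_0)\le1/10$.

Let $1\le\ell\le\lceil2\log_2K\rceil$ and $d=2\ell+c$. For large $m$ we have $d\le m/2$. By \eqref{E:ratio},
$$K':=K(m-d,r)\ge(1-2\gamma_0)^dK\ge(1-\xi)^\ell K,$$
and so $\lambda_\ell K\le(1-\xi)^3K'$. By Lemma~\ref{L:Bias} and \eqref{E:vanish}, the remaining $f$ with bias in $(2^{-\ell},2^{1-\ell}]$ contribute at most
$$2^{K-(1-\xi)K'+md}\cdot2^{-(K-u)+\lambda_\ell K}\le2^{u+md-\xi K'/2}.$$
Now $md=O(mr\log m)$ and $K'\ge(m/2r)^r$. Hence $md=o(K')$, by \eqref{E:big} if $r\ge6$ and directly if $2\le r\le5$. So each of the $O(m)$ values of $\ell$ contributes at most $2^{-m}$ when $m$ is large.
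\end{proof}

From now on, $\gamma_0$ denotes this constant, except in Section~\ref{S:Dual}, where it may be any number in $(0,\gamma)$.

\section{Bounding the moment III: The depth of a polynomial}\label{S:Depth}

For larger degrees, the bias alone does not carry enough information. We need to know where a polynomial is biased.

\begin{proposition}[Counting polynomials of given depth]\label{P:Depth}
Fix $0<\eta\le1/2$. For large $m$ and $\gamma_0m\le r\le\gamma m$, there is a family $\mathcal B$ of at most $2^{m^{O(1)}}$ subsets of $\F_2^m$, and a map $f\mapsto B(f)$ from $\RM(m,r)$ to $\mathcal B$, with the following properties.
\begin{enumerate}
\item For every $f$, we have $\big|\sum_{x\notin B(f)}(-1)^{f(x)}\big|\le\eta\,(N-|B(f)|)$.
\item If $B\in\mathcal B$ has density $\alpha$, then $\#\{f:B(f)=B\}\le2^{(1-\varrho(\alpha)+\eta)K}$.
\end{enumerate}
The implied constant depends only on $\gamma$ and $\eta$.
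\end{proposition}

We call the density of $B(f)$ the \emph{depth} of $f$.

\begin{proof}
Choose $\tau\in(0,1/2)$ with $2\tau+\Ent(\tau)\le\eta/3$, and put $\zeta=\tau^2/3$ and $p=1/2-\kappa/2$. Choose $d$ so large that, with $b=\lfloor pd\rfloor$,
\begin{equation}\label{E:d}
e^{-\kappa^2d/2}\le\eta/3\qquad\text{and}\qquad2^{K(d,b)+1}(1+\eta^2)^{-\zeta2^{d-1}}\le\zeta.
\end{equation}
This is possible because $p<1/2$ gives $K(d,b)=o(2^d)$. Put $\theta=2^{-d-2^d}$. None of these constants depends on $m$.

\smallskip\noindent\emph{Step 1: Choosing $B(f)$.}
Let $F=(-1)^f$. Given a partition of $\F_2^m$, let $\phi$ be the function whose value on each cell is the average of $F$ there. Put
$$B=\{x:|\phi(x)|\ge\eta\},\qquad\psi=\operatorname{sign}(\phi)1_B.$$
Start with the trivial partition. If $\|(F-\phi)\psi\|_{U^d}>\theta$, apply Theorem~\ref{T:Inv} to $(F-\phi)\psi/2$. We obtain a $Q\in\mathcal Q_d$ with $|\E\,(F-\phi)\psi e^{-2\pi iQ}|\ge c$, where $c>0$ depends only on $d$. Refine the partition by the level sets of $Q$, and let $\phi'$ be the new average. The function $\psi e^{-2\pi iQ}$ is constant on the new cells, so $\E(\phi'-\phi)^2\ge c^2$. Hence $\E\phi'^2\ge\E\phi^2+c^2$. After at most $c^{-2}$ refinements we therefore reach
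\begin{equation}\label{E:unif}
\|(F-\phi)\psi\|_{U^d}\le\theta.
\end{equation}
Let $B(f)$ be the final $B$, and let $\mathcal B$ consist of the sets that arise. Property (1) holds because the complement of $B$ is a union of cells on which $|\phi|<\eta$. The final partition comes from boundedly many members of $\mathcal Q_d$ and has boundedly many cells. So there are at most $2^{m^{O(1)}}$ possibilities for $\psi$, and hence for $B$.

\smallskip\noindent\emph{Step 2: Restricting to a random subspace.}
Define
$$q=1+\eta^21_B-\eta F\psi,\qquad\tilde q=1+\eta^21_B-\eta\phi\psi.$$
Then $0\le q\le2$. Also $0\le\tilde q\le1$, since $\phi\psi=|\phi|\ge\eta$ on $B$. By \eqref{E:unif}, $\|q-\tilde q\|_{U^d}\le\theta$. Replacing $q$ by $\tilde q$ one factor at a time and using \eqref{E:GCS}, we find that for every $A\subset\F_2^d$,
\begin{equation}\label{E:prod}
\E_{x,h}\prod_{\omega\in A}q(x+\omega h)\le1+2^d2^{2^d}\theta=2.
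\end{equation}

Call $(x,h)$ \emph{bad} if the support $A$ of some member of $\RM(d,b)$ satisfies
$$\#\{\omega\in A:x+\omega h\in B\}\ge\zeta2^d\qquad\text{and}\qquad\sum_{\omega\in A}(F\psi)(x+\omega h)\le0.$$
For such an $A$, the product in \eqref{E:prod} has at least $\zeta2^d$ factors equal to $1+\eta^2\pm\eta$, and the plus sign occurs at least as often as the minus sign. Its other factors are $1$. Since $(1+\eta^2)^2-\eta^2\ge1+\eta^2$, the product is at least $(1+\eta^2)^{\zeta2^{d-1}}$. By Markov's inequality, a union bound over $\RM(d,b)$, and \eqref{E:d}, a random pair $(x,h)$ is bad with probability at most $\zeta$.

For large $m$, the $h_i$ are linearly independent with probability at least $1/2$. So we can fix an independent tuple $h$ for which at most a fraction $2\zeta$ of the points $x$ are bad. Let $U$ be its span. Translation preserves $\RM(d,b)$, so whether $x$ is bad depends only on the coset $x+U$.

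\smallskip\noindent\emph{Step 3: Recovering $f$ on most of $B$.}
Let $V_U$ be the space of members of $\RM(m,r)$ that have degree at most $b$ on every coset of $U$. Choose coordinates in which $U$ is spanned by the first $d$ basis vectors. Then $V_U$ contains every monomial of degree at most $r$ that involves at most $b$ of the first $d$ variables. In a random monomial of a given degree $i\le r$, the number of these variables is hypergeometric with mean at most $\gamma d$. By Hoeffding's inequality and \eqref{E:d}, the codimension of $V_U$ is at most $e^{-\kappa^2d/2}K\le\eta K/3$.

Attach to $f$ the triple $(\psi,U,f+V_U)$. On each coset $C$ of $U$, the triple determines $f|_C$ up to adding a polynomial of degree at most $b$. Among these candidates, let $w|_C$ maximize $\sum_{x\in C}\psi(x)(-1)^{w(x)}$, with ties broken by a fixed rule. This defines a function $w$ that depends only on the triple.

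The set $A\subset C$ on which $w$ differs from $f$ is the support of a polynomial of degree at most $b$ on $C$. By maximality, $\sum_{x\in A}F(x)\psi(x)\le0$. So if $C$ is not bad, then $|A\cap B|<\zeta2^d$. Altogether, $w$ differs from $f$ at no more than $3\zeta N=\tau^2N$ points of $B$.

\smallskip\noindent\emph{Step 4: Counting.}
Let $B$ have density $\alpha$. We apply Lemmas~\ref{L:List} and~\ref{L:Rank} and use $|\varrho'|\le2$. Each triple whose $\psi$ has support $B$ comes from at most
$$2^{(1-\varrho(\alpha)+2\tau+\Ent(\tau)+o(1))K}\le2^{(1-\varrho(\alpha)+\eta/3+o(1))K}$$
polynomials. There are at most $2^{m^{O(1)}+md+\eta K/3}$ triples. Since $K\ge2^{\gamma_0m}$, property (2) follows for large $m$.
\end{proof}

\section{Bounding the moment IV: Combining the estimates}\label{S:Together}

\begin{proof}[Proof of Theorem~\ref{T:Mom}]
We may assume $\eps<1$. Let $s=K-u$ and $S=S_s$. By \eqref{E:vanish}, the polynomials of bias less than $-\eps$ contribute at most $2^u(1-\eps)^s\to0$. For $r\le\gamma_0m$, the theorem now follows from Proposition~\ref{P:Small}, with no restriction to an event.

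Suppose $\gamma_0m\le r\le\gamma m$, and let $\beta=\beta(\gamma)$. By Lemma~\ref{L:Low}, it remains to consider $f$ with $\bias f>\eps$ and $\wt f>\beta$. Apply Proposition~\ref{P:Depth} with $\eta=\kappa\eps\beta/20$. Let $\mathcal E$ be the event that
$$|S\setminus B|\ge(1-|B|/N-\eta)s\qquad\text{for all }B\in\mathcal B.$$
By Hoeffding's inequality, $1-\P(\mathcal E)\le|\mathcal B|e^{-2\eta^2s}\to0$.

Fix $B\in\mathcal B$, of density $\alpha$, and consider the remaining $f$ with $B(f)=B$. If there are any, then property (1) gives $\eps\le\alpha+\eta$, so $\alpha\ge\eps/2$.

First suppose $\alpha\le1-\beta/2$. Given its size, $S\setminus B$ is a uniformly random subset of the complement of $B$. By property (1), $f$ vanishes on at most a fraction $(1+\eta)/2$ of this complement. So for large $m$,
$$\P(f\in I(S)\text{ and }\mathcal E)\le\Big(\frac{1+\eta}2\Big)^{(1-\alpha-\eta)s}\le2^{-(1-\alpha-3\eta)K}.$$
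By property (2), the total contribution of these $f$ is at most
$$2^{(\alpha-\varrho(\alpha)+4\eta)K}=2^{(-\kappa\alpha(1-\alpha)+4\eta)K}\le2^{(-\kappa\eps\beta/4+4\eta)K}=2^{-\eta K}.$$

Now suppose $\alpha>1-\beta/2$. By property (2), there are at most $2^{(\beta/2+\eta)K}$ such $f$. Each vanishes on $S$ with probability at most $(1-\beta)^s\le2^{-\beta s}$. For large $m$, the total is again at most $2^{-\eta K}$.

Since $|\mathcal B|2^{-\eta K}\to0$, the theorem follows.
\end{proof}

\section{The dual moment: Counting short cycles}\label{S:Dual}

Our encoding of a cycle passes through sets that are no longer cycles, so we count a larger class. A set is \emph{$r$-cyclic} if it is a union of $r$-cycles. The empty set is allowed.

\begin{lemma}\label{L:Cyclic}
Let $X\subset\F_2^j$ and $r\ge1$.
\begin{enumerate}
\item If $X$ is $r$-cyclic, its intersection with any affine hyperplane is $(r-1)$-cyclic.
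\item If $X$ is $r$-cyclic, every $r$-basis of $X$ is $(r-1)$-cyclic.
\item The number of $r$-cyclic subsets of $X$ is at most $\sum_{i\le\nu_r(X)}\binom{|X|}i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The indicator function of an affine hyperplane has degree $1$. So the intersection of an $r$-cycle with a hyperplane is an $(r-1)$-cycle, which gives (1).

For (2), let $T$ be an $r$-basis. For each $x\in X\setminus T$ there is a unique $r$-cycle $A_x$ with $x\in A_x\subset T\cup\{x\}$, and these span the $r$-cycles in $X$. So each $y\in T$ lies in some $A_x$. Intersecting $A_x$ with a hyperplane that contains $y$ but not $x$ gives an $(r-1)$-cycle in $T$ through $y$.

For (3), an $r$-cyclic $Y\subset X$ is determined by the space of $r$-cycles it contains. Inside the $\nu_r(X)$-dimensional space of $r$-cycles in $X$, this subspace is cut out by the linear conditions that the points of $X\setminus Y$ be absent. Some $\nu_r(X)$ or fewer of these conditions suffice.
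\end{proof}

\begin{proposition}[Counting cyclic sets]\label{P:Count}
Let $1/\eta\ge2$ be an integer, let $r'=r-2/\eta\ge1$, and let $t\ge2$. Let $j_0$ be the least integer with $K(j_0,r')>t$, and suppose $j_0\le m$. Then the number of $r$-cyclic subsets of $\F_2^m$ of size $t$ is at most
$$2^{m^2+m}\left(\frac{C_\eta\,2^{j_0+2\Ent(\eta)(m-j_0)}}{t}\right)^t,$$
where $C_\eta$ depends only on $\eta$.
\end{proposition}

\begin{proof}
Note that $t<K(j_0,r')\le2^{j_0}$. For each $j$ and each non-zero $a\in\F_2^j$, fix a linear surjection $\pi_a:\F_2^j\to\F_2^{j-1}$ with kernel $\{0,a\}$, and a linear form $z_a$ with $z_a(a)=1$.

Let $X$ be $r$-cyclic of size $t$. For $j=m,m-1,\dots,j_0$, we construct an integer $r_j$ and an $r_j$-cyclic set $X_j\subset\F_2^j$ with at most $t$ points. We start with $X_m=X$ and $r_m=r$.

Given $X_j$ with $j>j_0$, choose $a\ne0$ so that $X_j$ contains at most $t^2/2^j$ pairs $\{x,x+a\}$. This is possible by averaging over $a$. Put
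$$Y=\pi_a(X_j),\qquad Y_i=\pi_a(X_j\cap\{z_a=i\})\quad(i=0,1).$$
Then $X_j$ is determined by $a$, $Y_0$, and $Y_1$. By Lemma~\ref{L:Cyclic}(1), the sets $Y_0$ and $Y_1$ are $(r_j-1)$-cyclic, and so is their union $Y$. There are two kinds of steps.

\smallskip\noindent\emph{Cheap steps.} Suppose $\nu_{r_j-1}(Y)\le\eta t$. Let $r_{j-1}=r_j$, and let $X_{j-1}$ be the union of the $r_j$-cycles in $Y$. If $A\subset X_j$ is an $r_j$-cycle, the points with exactly one preimage in $A$ form an $r_j$-cycle in $Y$. So every point of $E_j=Y\setminus X_{j-1}$ has two preimages in $X_j$, and $|E_j|\le t^2/2^j$. We record $a$, $E_j$, $Y_0$, and $Y_1$. By Lemma~\ref{L:Cyclic}(3), once $Y$ is known there are at most $2^{2\Ent(\eta)t}$ possibilities for $(Y_0,Y_1)$.

\smallskip\noindent\emph{Expensive steps.} Suppose $\nu_{r_j-1}(Y)>\eta t$. Let $r_{j-1}=r_j-2$, and let $X_{j-1}$ be an $(r_j-1)$-basis of $Y$. It is $r_{j-1}$-cyclic by Lemma~\ref{L:Cyclic}(2). We record $a$, $D_j=Y\setminus X_{j-1}$, $Y_0$, and $Y_1$. Once $Y$ is known there are at most $4^t$ possibilities for $(Y_0,Y_1)$.

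\smallskip
Each expensive step discards more than $\eta t$ points, so there are fewer than $1/\eta$ of them, and $r_j-1\ge r'$ throughout. At an expensive step, $D_j$ lies in the $(r_j-1)$-closure of $X_{j-1}$. This closure has rank at most $t$ in degree $r_j-1$, and hence in degree $r'$. By Theorem~\ref{T:Wei}, it has fewer than $2^{j_0}$ points.

We can rebuild $X$ from $X_{j_0}$ and the records by working upward in $j$. It remains to count the possibilities.
\begin{itemize}
\item The kinds of the steps and the vectors $a$ give a factor of at most $2^{m+m^2}$.
\item The pairs $(Y_0,Y_1)$ give a factor of at most $2^{2\Ent(\eta)t(m-j_0)}4^{t/\eta}$.
\item Put $\delta_j=t/2^j<2^{j_0-j}$. There are at most $(e/\delta_j^2)^{t\delta_j}$ possibilities for $E_j$. The function $x\log_2(e/x^2)$ increases on $(0,1/2]$, and $\sum_{i\ge1}2^{-i}(2i+\log_2e)<6$. So the $E_j$ together give a factor of at most $2^{6t}$.
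\item The set $X_{j_0}$ and the sets $D_j$ are at most $1/\eta$ sets, of total size at most $t$. Each lies in a set of size at most $2^{j_0}$ that is known by the time it is needed. Numbering the elements of those sets, we encode them all by one subset of size at most $t$ of a set of size $2^{j_0}/\eta$. This gives a factor of at most $(e2^{j_0}/\eta t)^t$.
\end{itemize}
The product of these factors is the stated bound, with $C_\eta=2^64^{1/\eta}e/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Dual}]
We first compare dimensions in different numbers of variables. Let $r'\le\gamma m$. By \eqref{E:ratio}, the ratio $K(i,r')/K(i-1,r')$ is always at most $2$, and it is at most $1+2\gamma<2$ when $i\ge(1-\kappa)m$. For $0\le j<m$, at least a fraction $\kappa$ of the integers $i\in(j,m]$ satisfy this last inequality. Thus
\begin{equation}\label{E:growth}
\frac{K(m,r')}{K(j,r')}\le2^{(1-c)(m-j)},\qquad\text{where }c=\kappa\log_2\frac2{1+2\gamma}>0.
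\end{equation}

Choose $\eta$, with $1/\eta\ge2$ an integer, so that $2\Ent(\eta)\le c/2$. Let $r'=r-2/\eta$. Since $r\ge\gamma_0m$, \eqref{E:degree} gives $K\le C_1K(m,r')$ for large $m$, with $C_1$ depending only on $\gamma_0$ and $\eta$. Choose an integer $J\ge1$ with $2C_1C_\eta2^{-cJ/2}\le1/2$, and put $\delta=2^{-J-1}/C_1$.

Let $2^{r+1}\le t\le\delta K$, and define $j_0$ as in Proposition~\ref{P:Count}. Since $K(m-J,r')\ge2^{-J}K(m,r')>t$, we have $m-j_0\ge J$. Since $t\ge K(j_0-1,r')$, \eqref{E:growth} gives
$$K/t\le2C_12^{(1-c)(m-j_0)}.$$
A given set of size $t$ lies in $S_K$ with probability at most $(K/2^m)^t$. So the expected number of $r$-cycles of size $t$ in $S_K$ is at most
$$2^{m^2+m}\left(C_\eta\frac Kt\,2^{-(1-c/2)(m-j_0)}\right)^t\le2^{m^2+m}\left(2C_1C_\eta2^{-cJ/2}\right)^t\le2^{m^2+m-t}.$$
The sum of this over $t\ge2^{r+1}\ge2^{\gamma_0m}$ tends to $0$.
\end{proof}

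\section{From the moments to the distribution}\label{S:Dist}

We first show that slightly fewer than $K$ points usually impose independent conditions.

\begin{lemma}\label{L:Indep}
There is a constant $C=C(\gamma)$ such that for each fixed $u\ge1$ and $1\le r\le\gamma m$,
$$\P(\nu_r(S_{K-u})>0)\le C2^{-u}+o(1).$$
\end{lemma}

\begin{proof}
Let $s=K-u$, so that $|I(S_s)|=2^{u+\nu_r(S_s)}$.

Suppose $r\le\gamma_0m$. By Proposition~\ref{P:Small} and \eqref{E:vanish},
$$\E|I(S_s)|\le1+2^u(1+K^{-2})^s+o(1)=1+2^u+o(1).$$
On the other hand, $\E|I(S_s)|\ge2^u+2^u\P(\nu_r(S_s)>0)$. This proves the lemma in this range.

Suppose $r\ge\gamma_0m$. Let $P$ be the probability that $x_{s+1}$ lies in an $r$-cycle contained in $S_{s+1}$. By symmetry, $P$ is the expected fraction of the points of $S_{s+1}$ that lie in such a cycle. Since $S_{s+1}\subset S_K$, Theorem~\ref{T:Dual} gives
$$P\ge\delta\,\P(\nu_r(S_{s+1})>0)-o(1)\ge\delta\,\P(\nu_r(S_s)>0)-o(1).$$

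Also, $P$ is the probability that $x_{s+1}$ lies in the $r$-closure of $S_s$. As the closure contains $S_s$, this is at most the expected density of the closure. By orthogonality of characters, that density is
$$\frac1{|I(S_s)|}\sum_{f\in I(S_s)}\bias f.$$
For any fixed $\eps>0$, Theorem~\ref{T:Mom} shows that this is at most $2^{-u}+\eps$ with probability tending to $1$. Hence $P\le2^{-u}+o(1)$, and the lemma holds with $C=\max(1,1/\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
Fix $u>|v|$ and $\eps>0$, and let $s=K-u$. By Lemma~\ref{L:Indep} and Theorem~\ref{T:Mom}, with probability at least $1-C2^{-u}-o(1)$ the space $I(S_s)$ has dimension $u$ and all its non-zero members have $|\bias f|\le\eps$. Condition on such an $S_s$, and choose a basis $f_1,\dots,f_u$ of $I(S_s)$.

For uniform $x\in\F_2^m$, every non-trivial Fourier coefficient of the distribution of $(f_1(x),\dots,f_u(x))$ has absolute value at most $\eps$. So this distribution is within $2^u\eps$ of uniform in total variation. Since $K=o(N)$, the points $x_{s+1},\dots,x_{K+v}$ are within $o(1)$ of independent uniform points. Therefore the $(u+v)\times u$ matrix $(f_j(x_{s+i}))$ is within $(u+v)2^u\eps+o(1)$ of a uniformly random matrix. Its kernel is isomorphic to $I(S_{K+v})$.

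Let $p_u$ be the probability that a uniformly random $(u+v)\times u$ matrix over $\F_2$ has a kernel of dimension $k$. Letting $m\to\infty$ and then $\eps\to0$, we obtain
$$\limsup_{m\to\infty}\big|\P(\dim I(S_{K+v})=k)-p_u\big|\le C2^{-u}.$$
By the classical count of matrices of given rank (see \cite{FG}), $p_u$ tends to the right-hand side of Theorem~\ref{T:Main} as $u\to\infty$.
\end{proof}

\section{Consequences for decoding}\label{S:Codes}

Words of $\RM(m,r)$ are determined by their values on $S$ exactly when $I(S)=0$. Words of $\RM(m,m-r-1)$ are determined by their values off $S$ exactly when $\nu_r(S)=0$. Two cases of Theorem~\ref{T:Main} therefore give the following.

\begin{corollary}\label{C:Fixed}
Let $1\le r\le\gamma m$ and fix $v\ge0$. Each of the following has probability tending to $\prod_{i>v}(1-2^{-i})\ge1-2^{-v}$.
\begin{enumerate}
\item The code $\RM(m,r)$ can be decoded from $K+v$ random coordinates.
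\item The code $\RM(m,m-r-1)$ can be decoded after $K-v$ random coordinates are erased.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{C:BEC}]
Let $S$ be the marked set. Given its size, $S$ is uniformly random. Since $K\to\infty$ and $K=o(N)$, the variable $(|S|-K)/\sqrt K$ is asymptotically normal with mean $z$ and variance $1$. In (1), decoding is impossible for any linear code of dimension $K$ when $|S|<K$. When $|S|\ge K+v$, it succeeds for $\RM(m,r)$ with probability at least $1-2^{-v}-o(1)$, by Corollary~\ref{C:Fixed} and monotonicity. Letting $v\to\infty$ gives the limit $\Phi(z)$ and its optimality. The proof of (2) is the same, using $|S|>K$ and $|S|\le K-v$.
\end{proof}

There is also a consequence for errors. Building on \cite{ASW}, Saptharishi, Shpilka, and Volk \cite{SSV} gave an algorithm, running in time polynomial in $2^m$, that corrects every error pattern in $\RM(m,m-2r-2)$ whose support $S$ has $\nu_r(S)=0$. Combining this with Corollary~\ref{C:Fixed}(2), we obtain the following.

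\begin{corollary}
Let $1\le r\le\gamma m$, and let $v=v(m)\le K$ tend to infinity. Then $\RM(m,m-2r-2)$ can be decoded in polynomial time from $K-v$ random errors, with probability tending to $1$.
\end{corollary}

\end{document}
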